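\documentclass[twoside]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\g}{\gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\df}{def}

\begin{document}

\title{\bf Delocalization of Hecke eigenfunctions\\ on division algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that a Hecke-Maass form of eigenvalue $\lambda$ has mass $O(\lambda^{-c\delta^2})$ on every set of
volume $\lambda^{-\delta}$, and hence has $L^1$ norm $\lambda^{-o(1)}$. The result holds on the congruence quotients
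attached to a division algebra of any degree over any number field, provided the algebra remains a division algebra at
one place.
\end{abstract}

\section{Introduction}\label{sec:intro}

Hecke-Maass forms of large eigenvalue are expected to spread out over the manifold on which they live. For surfaces,
Iwaniec and Sarnak \cite{IS} conjectured that an eigenfunction $\phi$ with Laplace eigenvalue $\lambda$ satisfies
\begin{equation}\label{conj}
   \|\phi\|_s \ \ll_\e \ \lambda^{\e}\,\|\phi\|_2 \qquad (\,2\le s\le\infty\,).
\end{equation}
In higher dimension this is false for $s=\infty$ \cite{RS,BM}. The counterexamples concern values at special points,
and leave a more basic question open: can a substantial part of the mass of $|\phi|^2$ lie on a set of volume
$\lambda^{-\delta}$? Quantum unique ergodicity does not decide the question, since the set may vary with $\phi$.
Amplification treats thin neighborhoods of special submanifolds, but depends on their shape. We shall show that the
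answer is no, for sets of arbitrary shape, on quotients of arbitrarily large rank.

Let $D$ be a central division algebra of degree $n\ge2$ over a number field $F$. We assume throughout that
\begin{equation}\label{hyp}
   D\otimes_F F_v \ \text{ is a division algebra for at least one place $v$.}
\end{equation}
Since $n$ is the least common multiple of the local indices, this is automatic when $n$ is a prime power. Let
$G=PGL_1(D)$, let $\A$ be the adele ring of $F$, and let $K$ be a compact open subgroup of $G(\A_f)$. Then
\[
   X \ = \ G(F)\backslash G(\A)/K
\]
is a compact manifold of dimension $d=(n^2-1)[F:\Q]$, a finite union of congruence quotients of
$G_\infty=G(F\otimes\mathbb R)$. We give it the Riemannian metric induced by a left invariant metric on $G_\infty$,
and normalize its volume to be $1$. A {\it Hecke eigenfunction\/} is a function in $L^2(X)$ which is an eigenfunction
of the Hecke operators outside a fixed finite set of places. For the metric defined by a Cartan involution,
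Hecke-Maass forms on the associated locally symmetric space pull back to Laplace eigenfunctions on $X$.

\begin{thm}\label{mainthm}
There are constants $c,C>0$, depending only on $n$ and $[F:\Q]$, with the following property. Let $\phi$ be a Hecke
eigenfunction on $X$, with $\|\phi\|_2=1$, which is also a Laplace eigenfunction of eigenvalue $\lambda\ge 2$. Then for
$0<\delta\le1$ and every measurable $E\subset X$,
\[
   \vol(E)\le\lambda^{-\delta}\quad\Longrightarrow\quad \int_E|\phi|^2\ \ll_{X,\delta}\ \lambda^{-c\delta^2}.
\]
Moreover
\[
   \|\phi\|_s\gg_{X,s,\e}\lambda^{-\e}\quad(\,0<s<2\,),\qquad\quad
   \|\phi\|_s\ll_{X,s}\lambda^{C(s-2)^2}\quad(\,2<s<\infty\,).
\]
\end{thm}

The theorem is unconditional and applies to every individual form, with no regularity assumption on its spectral
parameter. The bound for $s<2$ is optimal up to the $\e$. We do not prove (\ref{conj}) for any $s>2$.

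On a general compact manifold of dimension $m$, the best lower bound for the $L^1$ norm is $\lambda^{-(m-1)/8}$, due to
Sogge and Zelditch \cite{SZ}. The upper bounds of Sogge \cite{So}, their higher rank versions by Marshall \cite{Ma},
and the arithmetic improvements in \cite{Hou,HH} have exponents which vanish only to first order at $s=2$. For the
modular surface, which is not one of our spaces, Ki \cite{Ki} obtains (\ref{conj}) for $s=4$. Closest to our argument
are the bounds of Bourgain-Lindenstrauss \cite{BL} and Silberman-Venkatesh \cite{SV} for the mass of thin tubes. They
supply the positive entropy in the proofs of quantum unique ergodicity for surfaces \cite{Lin}, and for non-degenerate
sequences on division algebras of prime degree \cite{SV}; for composite degree see \cite{AS}. Like those bounds, ours
uses only the Hecke operators:

\begin{thm}\label{heckethm}
There is a constant $c_1>0$, depending only on $n$ and $[F:\Q]$, such that the following holds for $0<\delta\le 1$ and
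$0<r<1$. If $E\subset X$ is covered by at most $r^{\delta-d}$ balls of radius $r$, then every Hecke eigenfunction
$\phi$ satisfies
\[
   \int_E|\phi|^2\ \ll_{X,\delta}\ r^{c_1\delta^2}\,\|\phi\|_2^2\,.
\]
\end{thm}

One consequence is that a weak limit of measures $|\phi|^2$, for any sequence of normalized Hecke eigenfunctions,
vanishes on all sets of Hausdorff dimension less than $d$. Indeed, such a set can be covered by arbitrarily small open
balls of dyadic radii $r_i$ with $\sum r_i^{d-\delta}\le1$, and one applies the theorem to each radius.

Theorem~\ref{mainthm} follows just as quickly. By Sobolev's inequality, $\phi$ and its gradient are $O(\lambda^d)$. Put
$r=\lambda^{-d-1}$, let $0<t\le d+1$, and suppose $\lambda$ is large. Then $|\phi|\ge\lambda^t/2$ within distance $r$
of the set $\{|\phi|\ge\lambda^t\}$, so this set is covered by $O(\lambda^{-2t}r^{-d})$ balls of radius $r$.
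Theorem~\ref{heckethm}, with $\delta=t/(d+1)$, gives
\begin{equation}\label{tail}
   \int_{|\phi|\ge\lambda^t}|\phi|^2\ \ll_t\ \lambda^{-c_2t^2},\qquad c_2=c_1/(d+1).
\end{equation}
The choice $t=\delta/4$ proves the first assertion of theorem~\ref{mainthm}. For $s<2$, (\ref{tail}) implies
$\frac12\le\lambda^{t(2-s)}\|\phi\|_s^s$, and $t$ may be arbitrarily small. For $s>2$ we separate the ranges
$\lambda^t\le|\phi|<\lambda^{t+s-2}$, with $t$ a multiple of $s-2$, and observe that
$(t+s-2)(s-2)-c_2t^2\le(1+\frac1{4c_2})(s-2)^2$.

The proof of theorem~\ref{heckethm} rests on an expansion property of the sum of the Hecke operators at primes of size
$P$, a small power of $1/r$. Rankin-Selberg theory bounds the number of Hecke edges within a sparse set, and a set
carrying much of the mass of $\phi$ would nearly attain that bound. To exclude this, we follow a long path in the set,
and use the commutativity of the Hecke correspondences to carry along an edge belonging to one more prime $p$. The far
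end of that edge traces out a second path. Near equality in the spectral bound forces the edge to be almost
independent of both paths. The closed loops mix rapidly modulo $p^2$, so the edge must then point in nearly all
directions, as seen from either of its ends. That violates the spectral bound.

Several of the ideas are borrowed. The amplifier is that of \cite{IS}. Carrying local information at one place along
the dynamics at others recalls the product structure of conditional measures in \cite{EK,Lin}. The mixing estimate,
proved in the appendix, follows the method of Bourgain-Gamburd \cite{BG}, with the non-splitting of $SL_n(\Z/p^2\Z)$
entering as in Bourgain-Varj\'u \cite{BV}. We keep track of exponents with Hrushovski's coarse dimension \cite{Hr}.

\section{Hecke correspondences at small scales}\label{sec:hecke}

Fix an order in $D$ and a sufficiently large finite set $S$ of places. By a {\it prime\/} $p$ we mean a prime of $F$ of
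degree one outside $S$, and we use the same letter for its norm. Thus $F_p=\Q_p$, the completed order is $M_n(\Z_p)$,
and $K_p=PGL_n(\Z_p)$. Put
\[
   a_{\pm1}=\operatorname{diag}(p^{\pm1},1,\dots,1),\qquad a_0=\operatorname{diag}(p,1,\dots,1,p^{-1}).
\]
For $\mu\in\{0,\pm1\}$ let $\Omega^\mu_p=K_pa_\mu K_p/K_p$, and define
$T^\mu_pf(x)=\sum_{aK_p\in\Omega_p^\mu}f(xa)$. These operators commute, the adjoint of $T_p^\mu$ is $T_p^{-\mu}$, and
\begin{equation}\label{heckerel}
   T^1_p\,T^{-1}_p\ =\ T^0_p+|\Omega^1_p|\,.
\end{equation}
We attach three constants to $\mu$:
\[
   (\Delta,\vt)=\begin{cases}(n-1,\ 1)&\text{if }\mu=\pm1,\\[2pt]
   \big(2n-2,\ \frac2{n^2+1}\big)&\text{if }\mu=0,\end{cases}
   \qquad\quad h=1+\frac\Delta2\,.
\]
Then $|\Omega_p^\mu|\asymp p^\Delta$. Given $\delta$ and $r$, let $P=\lfloor r^{-\delta/(6n)}\rfloor$, and let $\cP$
be the set of primes with $P<p\le2P$, so that $|\cP|\asymp P/\log P$.

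\begin{thm}\label{expthm}
There is a constant $c_0>0$, depending only on $n$ and $[F:\Q]$, such that the following holds when $r$ is small in
terms of $X$ and $\delta$. If $E$ is as in theorem~\ref{heckethm} and $f\in L^2(X)$ vanishes outside $E$, then for each
$\mu$
\[
   \Big\|\sum_{p\in\cP}T_p^\mu f\Big\|_2\ \le\ P^{\,h-c_0\delta}\,\|f\|_2\,.
\]
\end{thm}

This implies theorem~\ref{heckethm}. For if $T^1_p\phi=t_p\phi$, then $T^0_p\phi=(|t_p|^2-|\Omega^1_p|)\phi$ by
(\ref{heckerel}). Hence for one of $\mu=0,1$, the eigenvalue of $T_p^\mu$ has modulus $\gg P^{\Delta/2}$ for at least
half of the $p\in\cP$. It follows that $\sum_pT_p^\mu|\phi|\gg P^h(\log P)^{-1}|\phi|$ pointwise, and so
\[
   \frac{P^h}{\log P}\int_E|\phi|^2\ \ll\ \Big\langle|\phi|,\sum_{p\in\cP}T_p^{-\mu}(1_E|\phi|)\Big\rangle
   \ \le\ P^{\,h-c_0\delta}\|\phi\|_2^2\,.
\]

The rest of the paper is devoted to theorem~\ref{expthm}, with $\mu$ and $\delta$ fixed. Its validity does not depend
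on $K$: one passes up and down a finite covering by pulling back $|f|$, or summing it over the fibers, and both
operations commute with the $T_p^\mu$. We may therefore take $K$ to be a product of local groups with two further
properties. First, if $n>2$ the place $v$ in (\ref{hyp}) is finite and $G(F_v)$ is compact; we require $K_v=G(F_v)$.
Second, at another finite place $v'\in S$ we take $K_{v'}$ to be neat, meaning that the eigenvalues of $\Ad(k)$ generate
a torsion free group for each $k\in K_{v'}$.

Choose a maximal $r$-separated subset of $X$, and partition $X$ into the corresponding Voronoi {\it cells}. There are
$\asymp r^{-d}$ of them, each of volume $\asymp r^d$ and within distance $r$ of its center. The center of the cell $x$
has a representative $g_x\in G(\A)$ which lies in a fixed compact set and has trivial components outside $S$.

An {\it edge\/} from $x$ to $y$, with prime $p\in\cP$, is a triple $e=(x,\g,y)$ with $\g\in G(F)$ such that
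$g_x^{-1}\g g_y$ lies within $6r$ of the identity in $G_\infty$, in $K_pa_{\pm\mu}K_p$ at $p$, and in $K$ at all other
finite places. The edge is {\it short\/} if $6r$ can be replaced by $2r$. Its {\it direction\/} is the coset
$\g K_p\in\Omega_p^{\pm\mu}$, and its {\it reverse\/} is $(y,\g^{-1},x)$.

\begin{lem}\label{edgelem}
Given $x$, $p$, and $u\in\Omega_p^{\pm\mu}$, there is a short edge from $x$ with direction $u$. The number of all edges
from $x$ with direction $u$ is $O(1)$.
\end{lem}

\begin{proof}
Let $u=aK_p$. The point $g_xa$ lies in some cell $y$, so $g_xa=\g g_ybk$ with $\g\in G(F)$, $k\in K$, and
$b\in G_\infty$ within $r$ of the identity. Then $(x,\g,y)$ is the required edge. For any edge from $x$ with direction
$u$, the center of the target lies within $6r$ of $g_xa$, which leaves $O(1)$ targets. If two such edges $(x,\g,y)$,
$(x,\g',y)$ have the same target, then $\g^{-1}\g'$ lies in a fixed compact subset of $G(\A)$, hence in a fixed finite
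set.
\end{proof}

A {\it path\/} $w$ of length $k$ is a sequence of edges $(x_{i-1},\g_i,x_i)$, $1\le i\le k$, whose primes $p_i$ are
distinct. Its {\it product\/} is $\g=\g_1\cdots\g_k$. The $p_i$ are exactly the primes at which $\g\notin K_p$, and the
$i$-th edge has direction $(\g_1\cdots\g_{i-1})^{-1}\g K_{p_i}$. By lemma~\ref{edgelem},
\begin{equation}\label{product}
   \text{$x_0$ and $\g$ determine $w$ up to $O_k(1)$ possibilities.}
\end{equation}
An edge from $x_0$ and an edge from $x_k$ are {\it parallel along $w$\/} if they have the same prime, different from
all the $p_i$, and their directions $u$, $u'$ satisfy $u=\g u'$.

\begin{lem}\label{squarelem}
Let $f=(x,\sigma,y)$ and $e=(x,\g,x')$ be short edges with distinct primes $p$ and $q$. There is a short edge
$f'=(x',\sigma',y')$ parallel to $f$ along $e$. The triple $e'=(y,\sigma^{-1}\g\sigma',y')$ is an edge with prime $q$,
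along which the reverses of $f$ and $f'$ are parallel. Each of the pairs $(f,e)$, $(f',e)$, $(f',e')$ determines all
four edges up to $O(1)$ possibilities.
\end{lem}

\begin{proof}
Since $\g\in K_p$, lemma~\ref{edgelem} provides $f'$, with $\g\sigma'K_p=\sigma K_p$. Thus
$\g'=\sigma^{-1}\g\sigma'$ lies in $K_p$. At $q$ it lies in $K_q\g K_q$, and the three archimedean displacements add up
to at most $6r$. So $e'$ is an edge, and $\g'\sigma'^{-1}K_p=\sigma^{-1}K_p$. In each of the three pairs, parallelism
determines the source and direction of a third edge or of its reverse, and three of the edges determine the fourth.
\end{proof}

We now come to the spectral bound. Let $N_p(A,A')$ denote the number of edges with prime $p$ from one set of cells $A$
to another $A'$.

\begin{lem}\label{speclem}
Suppose $|A'|\le r^{-d}P^{-2n}$. For any sets of cells $A$ and $A_p$,
\begin{align*}
   \sum_{p\in\cP}N_p(A,A')\ &\ll_\e\ P^{\,h+\e}\,|A|^{1/2}|A'|^{1/2},\\
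   \sum_{p\in\cP}N_p(A_p,A')\ &\ll_\e\ P^{\,h-\vt/2+\e}\Big(\sum_{p\in\cP}|A_p|\Big)^{1/2}|A'|^{1/2}.
\end{align*}
\end{lem}

\begin{proof}
Convolve the characteristic function of the $10r$-neighborhood of $A'$ with a smooth bump of radius $r$ and integral
$1$. The result $f\ge 0$ has $\|f\|_2^2\asymp r^d|A'|$, and
$N_p(A,A')\ll r^{-d}\langle1_A,(T^\mu_p+T_p^{-\mu})f\rangle$. By Cauchy-Schwarz it suffices to prove, for $\mu$ and
likewise for $-\mu$,
\begin{equation}\label{opbounds}
   \Big\|\sum_pT_p^\mu f\Big\|_2\ll P^{\,h+\e}\|f\|_2\,,\qquad
   \sum_p\|T^\mu_pf\|_2^2\ll P^{\,2h-\vt+\e}\|f\|_2^2\,.
\end{equation}
Decompose $f$ according to the automorphic representations $\pi$ of $G(\A)$. The one dimensional $\pi$ consist of
locally constant functions, so their part $f_0$ of $f$ has norm $\ll\int f\ll P^{-n}\|f\|_2$. Hence
$\|T_p^\mu f_0\|_2\ll P^{\Delta/2}\|f\|_2$, which is acceptable. If $Z$ is an element of degree $j$ in the center of
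the enveloping algebra, then $\|Z^mf\|_2\ll_m r^{-jm}\|f\|_2$. The $\pi$ on which $Z$ acts by a scalar larger than
$r^{-j-1}$ therefore contribute $O_m(r^m\|f\|_2)$ to $f$. We are left with infinite dimensional $\pi$ whose
infinitesimal characters have size $r^{-O(1)}$.

By the Jacquet-Langlands correspondence \cite{Ba,BR}, $\pi$ has a transfer $\pi'$ in the discrete spectrum of
$GL_n(\A)$. It agrees with $\pi$ outside $S$, it has the same infinitesimal character, and at the finite places in $S$
its cuspidal support is determined by that of $\pi$. Only finitely many Bernstein components have vectors fixed by a
given compact open subgroup, so $\pi'$ has analytic conductor $r^{-O(1)}$. Moreover $\pi'$ is cuspidal. This is clear
for $n=2$. For $n>2$ the component $\pi_v$ is trivial, so $\pi'_v$ is trivial or Steinberg. The former would make
$\pi'$ one dimensional, and the latter is generic, hence not a component of a residual representation \cite{MW}.

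Let $\lambda(p)$ be the normalized Hecke eigenvalues of $\pi'$. Li's theorem \cite[theorem 2]{Li} (see
\cite[\S2]{TZ} for number fields) bounds $L(1+\e,\pi'\times\widetilde\pi')$ by an arbitrarily small power of the
conductor, and this Dirichlet series has nonnegative coefficients. Together with the bound of Luo-Rudnick-Sarnak
\cite{LRS}, we get
\[
   \sum_{p\in\cP}|\lambda(p)|^2\ll P^{1+\e},\qquad |\lambda(p)|^2\ll p^{\,1-2/(n^2+1)}.
\]
The eigenvalue of $T_p^\mu$ on $\pi$ is $O(P^{\Delta/2}|\lambda(p)|)$ if $\mu=\pm1$, and
$O(P^{\Delta/2}(1+|\lambda(p)|^2))$ if $\mu=0$. Both parts of (\ref{opbounds}) follow.
\end{proof}

\section{Coarse dimension}\label{sec:dim}

We shall argue by contradiction. Suppose that $\eta>0$ is fixed, and that along a sequence $r\to0$ there are sets $E$
and functions $f$ as in theorem~\ref{expthm} with
\begin{equation}\label{contra}
   \Big\|\sum_{p\in\cP}T_p^\mu f\Big\|_2\ >\ P^{\,h-\eta}\|f\|_2\,.
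\end{equation}
Our goal is to prove $\eta\gg\delta$, with a constant depending only on $n$ and $d$; we may assume $\eta\le1$. Let
$\cA$ be the set of cells meeting $E$, and $\cA^+$ the set of cells which can be reached from $\cA$ by at most two
edges. Then $|\cA^+|\ll r^{\delta-d}P^{2+2\Delta}\le r^{-d}P^{-2n-2}$, so lemma~\ref{speclem} applies to all
$A'\subset\cA^+$.

For each $r$, code the cells, edges, paths, elements of $G(F)$, cosets in $G(F_p)/K_p$, and so on by natural numbers.
Expand $(\mathbb N,+,\cdot)$ by a constant for $P$ and by predicates for the countably many sets and relations among
these objects that we use. Finite sets and their cardinalities can be coded in such a structure. We work in a
nonprincipal ultraproduct of these structures. Thus an element is a sequence of elements indexed by $r$, and a
definable set $Y$ is a sequence of sets $Y_r$. Put
\[
   \dim Y\ =\ \lim\,\frac{\log|Y_r|}{\log P}\,,
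\]
the limit being taken along the ultrafilter. For a tuple $a$ and a finite set of parameters $B$, let $\dim(a/B)$ be the
infimum of $\dim Y$ over the $B$-definable sets $Y$ containing $a$. We omit $B$ when it is empty. The quantity
$\dim(a/B)$ decreases as $B$ grows, depends only on the type of $(a,B)$, and vanishes if $B$ determines $a$ up to $O(1)$
possibilities. We need three standard facts, for which see \cite{Hr} or \cite[\S2.1]{BB}:
\begin{itemize}
\item[a)] $\dim(a,b/B)=\dim(a/B,b)+\dim(b/B)$.
\item[b)] A nonempty $B$-definable set $Y$ contains an element $a$ with $\dim(a/B)=\dim Y$.
\item[c)] Given $a$ and $B\subset B'$, there is an $a'$ with the same type over $B$ as $a$, such that
$\dim(a'/B')=\dim(a/B)$.
\end{itemize}
We call $a'$ a copy of $a$ over $B$, independent of $B'$. The set of primes $\cP$ has dimension $1$, the set of edges
from a given cell has dimension $1+\Delta$, and the set of all cells has dimension
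\[
   M\ =\ 6nd/\delta\,.
\]

From now on, all edges have both ends in $\cA^+$. For an edge $e$ from $x$ to $y$ define
\[
   h(e)=h+\tfrac12(\dim y-\dim x),\qquad \df e=h(e)-\dim(e/x).
\]
By a), the {\it defect\/} $\df e$ equals $h-\frac12(\dim(e/x)+\dim(e/y))$, so it is unchanged by reversal.

\begin{lem}\label{dimlem}
Every edge $e$ from $x$ to $y$, with prime $p$, satisfies
\[
   \df e\ge0,\qquad \dim(p/x)\ge\vt-2\df e,\qquad \dim(e/x,p)\le h(e)-\vt/2\,.
\]
There is a short edge with $\df e\le\eta$ which has one end in $\cA$.
\end{lem}

\begin{proof}
Apply lemma~\ref{speclem} to definable sets of nearly minimal dimension containing $x$, $y$, and the pair $(x,p)$. This
gives
\[
   \dim e\le h+\tfrac12(\dim x+\dim y),\qquad \dim e\le h-\tfrac\vt2+\tfrac12(\dim(x,p)+\dim y).
\]
The first inequality says $\df e\ge0$. The second says $\dim(e/x)\le h(e)-\frac\vt2+\frac12\dim(p/x)$, which implies
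the other two claims.

By (\ref{contra}) there are nonnegative unit vectors $f$, $g$, with $f$ vanishing outside $E$, such that
$\langle\sum_pT^\mu_pf,g\rangle>P^{h-\eta}$. Write $f(x)$ and $g(x)$ for their $L^2$ norms on the cell $x$. If a point
$g_xb$ of the cell $x$ has the Hecke neighbor $g_xba=\g g_yb'k$ in the cell $y$, then $(x,\g,y)$ is a short edge with
direction $aK_p$. For a fixed edge, $b\mapsto b'$ is a left translation. Hence Cauchy-Schwarz gives
\[
   P^{\,h-\eta}\ \le\ \sum_{(x,\g,y)\ \text{short}}g(x)f(y)\,.
\]
Terms with a factor less than $r^{2d}$ are negligible. After a dyadic decomposition of the others, we find sets $A$ and
$A'\subset\cA$ joined by at least $P^{h-\eta-o(1)}|A|^{1/2}|A'|^{1/2}$ short edges. Include $A$ and $A'$ among the
predicates, and apply b) to the set of these edges.
\end{proof}

\section{Mixing along long paths}\label{sec:mixing}

In this section all paths have length
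\[
   k\ =\ \lceil15hM/\vt\rceil\,.
\]
A {\it loop\/} is an element $\g\g_0^{-1}$, where $\g$ and $\g_0$ are the products of two paths with the same source
and the same target. We shall show that loops generate Zariski dense subgroups, and then use their reductions modulo
$p^2$. The first lemma is a statement about a single, sufficiently small $r$. Its implied constants may depend on $X$
and $k$.

\begin{lem}\label{subgrouplem}
Let $b_1,\dots,b_j$ be loops, with $0\le j<n^2$, and let $H$ be the Zariski closure of the group they generate. Then
$H$ is connected, and the following hold for all but $O(1)$ primes $q\in\cP$.

{\rm a)} If $H\ne G$, the set $H(F)K_q/K_q$ has $O(P^{(\Delta-1)/2})$ points in $\Omega_q^{\pm\mu}$.

{\rm b)} If $H=G$, the $b_i$ lie in $K_q$, and no proper subgroup of $PSL_n(\F_q)$ contains all their reductions.
\end{lem}

\begin{proof}
A loop is semisimple and conjugate to an element of $K_{v'}$, so the Zariski closure of the group it generates is a
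torus. Hence $H$ is connected.

Let $\mathfrak g\subset D$ be the space of elements of trace zero, with a fixed basis. The entries of $\Ad(b_i)$ are
bounded at the places in $S$, and integral elsewhere except at $2k$ primes or fewer, where they have size $P^{O(1)}$.
Thus they have height $P^{O(1)}$. Solving linear equations, we find lifts $\tilde b_i\in D^\times$ of height
$P^{O(1)}$. We shall repeatedly use that a nonzero element of $F$ of height $P^{O(1)}$ is a unit at all but $O(1)$
primes in $\cP$. In particular we may assume $\tilde b_i\in GL_n(\Z_q)$.

Suppose first that the $b_i$ fix a nonzero $\xi\in\mathfrak g$, which we may take of height $P^{O(1)}$. The field
$F(\xi)$ has degree $n/m$ over $F$, for some $m\le n/2$. For all but $O(1)$ primes, $\xi$ is integral and its minimal
polynomial is separable modulo $q$. On the reduction of any $\xi$-stable lattice in $\Q_q^n$, each eigenvalue of $\xi$
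then has multiplicity $m$. So such a lattice has $O(q^{m-1})$ stable sublattices, and $O(q^{m-1})$ stable
superlattices, of index $q$. Since $H$ fixes $\xi$, the points of $H(F)K_q/K_q$ are classes of $\xi$-stable lattices.
At most $O(q^{m-1})$ of them lie in $\Omega_q^{\pm1}$. At most $O(q^{2m-2})$ lie in $\Omega^0_q$, as one sees by
intersecting with $\Z_q^n$. This proves a) in the present case.

Suppose next that $H\neq G$ but no such $\xi$ exists. By the double centralizer theorem the $\tilde b_i$ generate $D$.
Thus $H$ is semisimple, and its simply connected cover acts irreducibly on $V=\overline F{}^{\,n}$, with Tits algebra
$D$. The Brauer class of a Tits algebra is annihilated by the order $o$ of the central character \cite{Ti}. Over a
number field index equals exponent, so $n$ divides $o$. Write $V=\bigotimes V_i$ according to the simple factors over
$\overline F$. Then $o$ is the least common multiple of the orders $o_i$ of the central characters of the $V_i$, and
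$o_i$ divides $\dim V_i$. Hence $o_i=\dim V_i$, and these numbers are pairwise coprime. The only simple group with an
$n$-dimensional representation whose central character has order $n$ is $SL_n$. As $H\ne G$, we conclude that $H$
preserves a decomposition $V=V'\otimes V''$, with coprime dimensions greater than $1$.

Words of bounded length in the $\tilde b_i$ span $D$, so they span $M_n(\Z_q)$ for all but $O(1)$ primes. Over a
suitable finite extension of $\Q_q$, the bounded group generated by the $b_i$ fixes the classes of lattices
$\Lambda'\subset V'$ and $\Lambda''\subset V''$. Then $\Lambda'\otimes\Lambda''$ is stable under the $\tilde b_i$,
hence is a multiple of the standard lattice. The exponents of the elementary divisors of any element of $H(F)$
therefore have the form $\alpha_i+\alpha'_j$, with $i\le\dim V'$ and $j\le\dim V''$. If $\alpha$ or $\alpha'$ is
constant, no exponent is simple. Otherwise there are at least three distinct exponents; if there are exactly three,
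and both extreme ones are simple, then $\dim V'=\dim V''=2$. So no element of $H(F)$ has the type of $a_{\pm1}$ or
$a_0$, and a) holds again.

For b) we need that, for large $q$, a proper subgroup of $PSL_n(\F_q)$ either has order $O_n(1)$ or acts reducibly on
$\mathfrak{sl}_n(\overline\F_q)$. Indeed, if its order is divisible by $q$, the logarithms of its unipotent elements
span a nonzero invariant subspace, which is proper by Nori's theorem \cite[theorem A]{No}. If not, its preimage in
$SL_n(\F_q)$ has a normal abelian subgroup of bounded index, by Jordan's theorem. Either that subgroup is central, or
its fixed space in $\mathfrak{sl}_n$ is proper, nonzero and invariant.

Now let $H=G$. By Burnside's theorem, words of bounded length in the $\Ad(b_i)$ span $\operatorname{End}\mathfrak g$.
Also some $b_i$ has infinite order. Outside $O(1)$ primes, the words still span modulo $q$, and the order of $b_i$
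modulo $q$ exceeds any prescribed constant. Both alternatives are thereby excluded.
\end{proof}

We return to the ultraproduct, where Zariski density means Zariski density for almost all $r$.

\begin{lem}\label{denselem}
Let $w$ be a path from $z$ to $z'$, and $B$ a finite set containing $z$ and $z'$, such that $\dim(w/B)\ge kh-3M$. Let
$w_0,\dots,w_{n^2-1}$ be copies of $w$ over $B$, each independent of its predecessors, with products
$\g_0,\dots,\g_{n^2-1}$. Then the loops $\g_j\g_0^{-1}$ generate a Zariski dense subgroup of $G$.
\end{lem}

\begin{proof}
Let $H_j$ be the Zariski closure of the group generated by $\g_1\g_0^{-1},\dots,\g_j\g_0^{-1}$. These groups are
connected. It suffices to rule out that $H_j\ne G$ and $\g_{j+1}\in H_j(F)\g_0$, for then the dimension of $H_j$
increases until it reaches $n^2-1$.

Suppose this happens. Put $B'=B\cup\{w_0,\dots,w_j\}$, and let $e_1,\dots,e_k$ be the edges of $w_{j+1}$, with primes
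$p_i$. Write $d_i=\dim(e_i/B',e_1,\dots,e_{i-1})$, so that $\sum d_i=\dim(w/B)$. Call $q$ exceptional if
$\g_0\notin K_q$, or if the bound of lemma~\ref{subgrouplem}a) for $H_j$ fails at $q$. The exceptional primes form a
$B'$-definable set of bounded size.

If $p_i$ is exceptional, then $d_i\le h(e_i)-\vt/2$ by lemma~\ref{dimlem}. If not, the pair $(p_i,\g_{j+1}K_{p_i})$
has dimension at most $1+\frac12(\Delta-1)=h-\frac12$ over $B'$. Together with $z$ and the earlier edges, this pair
determines $e_i$ up to $O(1)$ possibilities, so $d_i\le\min(h(e_i),h-\frac12)$. The dimensions of the two ends of an
edge differ by at most $1+\Delta$, whence $h(e_i)-h+\frac12\le h$. In both cases, therefore,
\[
   d_i\ \le\ h(e_i)-\frac{\vt}{2h}\Big(h(e_i)-h+\frac12\Big).
\]
The sum of the $h(e_i)$ telescopes to $kh+\frac12(\dim z'-\dim z)$. Hence
\[
   \dim(w/B)\ \le\ kh+\frac M2-\frac{\vt(k-M)}{4h}\ <\ kh-3M\,,
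\]
contrary to the hypothesis.
\end{proof}

By a {\it proper coset\/} we mean a set $Rg\subset PGL_n(\F_p)$, with $R$ a proper subgroup of $PSL_n(\F_p)$, or its
preimage in $PGL_n(\Z/p^2\Z)$ or $K_p$. Note that $K_p$ acts on $\Omega_p^{\pm\mu}$ through $PGL_n(\Z/p^2\Z)$. The
following estimate is proved in the appendix.

\begin{prop}\label{finiteprop}
For each $\beta>0$ there is a $\kappa=\kappa(n,\beta)>0$ such that the following holds for large $p$. Let $\nu$ be a
nonnegative measure on $PGL_n(\Z/p^2\Z)$, of total mass at most $1$, which gives mass at most $p^{-\beta}$ to every
proper coset. Then for all $U,U'\subset\Omega_p^{\mu}$,
\[
   \sum_g\nu(g)\,|U\cap gU'|\ \ll_n\ p^{-\Delta}|U||U'|+p^{-\kappa}|U|^{1/2}|U'|^{1/2}.
\]
\end{prop}

We fix $\beta=\vt/(8n^2)$, the corresponding $\kappa$, and $\tau=\min(\beta,\kappa/2)$. These constants do not depend
on $\delta$. The next proposition says that an edge which is almost independent of a long path, and gains almost no
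dimension when carried along it, points in almost all directions.

\begin{prop}\label{mixprop}
Let $w$ be a path from $z$ to $z'$ with $\dim w\ge kh-M+1$. Let $f$ and $f'$ be edges from $z$ and $z'$, with prime
$p$, which are parallel along $w$. Suppose that
\[
   \dim(p/z)\ge\vt-\tau,\quad \dim(f/w)\ge\dim(f/z)-\tau,\quad \dim(f'/z')\le\dim(f/z)+\tau.
\]
Then $\dim(f'/z')\ge\Delta+\vt-3\tau$.
\end{prop}

\begin{proof}
Let $B=\{z,z'\}$, let $\g$ be the product of $w$, and let $u=\g u'$ and $u'$ be the directions of $f$ and $f'$. By
(\ref{product}) and lemma~\ref{edgelem}, we may replace $w$, $f$, $f'$ by $\g$, $(p,u)$, $(p,u')$ when computing
dimensions over $B$. The second hypothesis implies $\dim(p/w)\ge\dim(p/z)-\tau$. Consequently
\begin{equation}\label{pindep}
   \dim(p/B)\ge\vt-2\tau,\qquad \dim(\g/B,p)\ge\dim(\g/B)-\tau.
\end{equation}

Let $\e>0$, and choose a $B$-definable set $Y\subset G(F)$ containing $\g$, with $\dim Y\le\dim(\g/B)+\e$. Starting
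from $Y\cap K_p$, remove the first proper coset which contains more than $p^{-\beta}|Y|$ of the remaining elements, and
repeat as long as possible. At most $p^\beta$ cosets are removed. The list of these cosets, and the set $Y^\flat$ which
remains, are definable over $B$ and $p$.

We claim that $\g\in Y^\flat$. If not, $\g$ lies in a proper coset $\cC$ with $\dim(\cC/B,p)\le\beta$. By
(\ref{pindep}),
\[
   \dim(\g/B,p,\cC)\ \ge\ \dim(\g/B)-\tau-\beta\ \ge\ kh-3M.
\]
Apply lemma~\ref{denselem} over $B\cup\{p,\cC\}$. The resulting $\g_j$ all lie in $\cC$, so the loops $\g_j\g_0^{-1}$
reduce into a proper subgroup of $PSL_n(\F_p)$, although they generate a Zariski dense group. By
lemma~\ref{subgrouplem}b), they determine $p$ up to $O(1)$ possibilities. Therefore
\begin{align*}
   n^2\dim(\g/B)\ &\ge\ \dim(\g_0,\dots,\g_{n^2-1}/B)\ =\ \dim(p,\g_0,\dots,\g_{n^2-1}/B)\\
   &\ge\ \dim(p/B)+n^2\big(\dim(\g/B)-\tau-\beta\big).
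\end{align*}
This gives $\vt-2\tau\le2n^2\beta=\vt/4$, which is false. The claim follows.

Put $s=\dim(u/B,p)$, $s'=\dim(u'/B,p)$, and $t=\dim(p/B)$. Choose sets of directions $U\ni u$ and $U'\ni u'$, definable
over $B$ and $p$, of dimensions at most $s+\e$ and $s'+\e$. Apply proposition~\ref{finiteprop} to the measure which
places mass $1/|Y|$ at the reduction of each element of $Y^\flat$. Since $u\in U\cap\g U'$ and $\e$ is arbitrary, we
obtain
\[
   \dim(\g,u/B,p)\ \le\ \dim(\g/B)+\max\big(s+s'-\Delta,\ \tfrac12(s+s')-\kappa\big).
\]
The left side equals $\dim(\g/B)+\dim(f/w)-t$. With $a=\dim(f/z)$ and $a'=\dim(f'/z')$, we have $t+s\le a$ and
$t+s'\le a'$. Thus
\[
   a-\tau\ \le\ \dim(f/w)\ \le\ \max\big(a+a'-t-\Delta,\ \tfrac12(a+a')-\kappa\big).
\]
The second entry of the maximum is less than $a-\tau$, because $a'\le a+\tau$ and $\kappa\ge2\tau$. Hence
$a'\ge\Delta+t-\tau$, and (\ref{pindep}) completes the proof.
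\end{proof}

\section{Proof of the expansion theorem}\label{sec:proof}

Let $m=k\lceil4n/\tau\rceil$. Since $m\ll_n M\ll_{n,d}1/\delta$, theorem~\ref{expthm} will follow once we show that
(\ref{contra}) is incompatible with
\begin{equation}\label{etasmall}
   (m+1)\,\eta\ \le\ \tau/4\,.
\end{equation}
We therefore assume both.

Let $f_0$ be the short edge provided by lemma~\ref{dimlem}, say from $x_0$ to $y_0$, and put $\eta_0=\df f_0\le\eta$.
We construct short edges $e_i$ from $x_{i-1}$ to $x_i$, for $1\le i\le m$. Take for $e_1$ a copy of $f_0$ over $x_0$,
independent of $f_0$. For $i>1$, take for $e_i$ a copy over $x_{i-1}$ of the reverse of $e_{i-1}$, independent of
$f_0,e_1,\dots,e_{i-1}$. Each $e_i$ has defect $\eta_0$ and one end in $\cA$. By independence and lemma~\ref{dimlem},
its prime has dimension at least $\vt-2\eta>0$ over all the earlier edges. So the primes of the $e_i$ differ from each
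other, and from the prime $p$ of $f_0$.

Lemma~\ref{squarelem} now yields short edges $f_i$ from $x_i$ to $y_i$, with prime $p$, and edges $e_i'$ from $y_{i-1}$
to $y_i$:
\[
\begin{array}{ccccccc}
   y_0&\xrightarrow{\ e_1'\ }&y_1&\xrightarrow{\ e_2'\ }&\cdots&\xrightarrow{\ e_m'\ }&y_m\\[3pt]
   {\scriptstyle f_0}\big\uparrow\ \ &&{\scriptstyle f_1}\big\uparrow\ \ &&&&{\scriptstyle f_m}\big\uparrow\ \ \\
   x_0&\xrightarrow{\ e_1\ }&x_1&\xrightarrow{\ e_2\ }&\cdots&\xrightarrow{\ e_m\ }&x_m
\end{array}
\]
All of these cells belong to $\cA^+$. Put $\alpha_i=\dim(f_i/x_i)$ and $\alpha_i'=\dim(f_i/y_i)$. Both numbers lie
between $0$ and $2n$, and
\begin{equation}\label{alphas}
   \alpha_i+\alpha_i'=2h-2\df f_i\,,\qquad \dim x_i-\dim y_i=\alpha_i'-\alpha_i\,.
\end{equation}

For $0\le j<l\le m$, consider the paths $w=(e_{j+1},\dots,e_l)$ and $w'=(e'_{j+1},\dots,e'_l)$. The independence of the
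$e_i$ gives the first of the following relations, and the inequalities $\df e_i'\ge0$ give the second:
\begin{equation}\label{pathdims}
\begin{aligned}
   \dim w\ &=\ (l-j)(h-\eta_0)+\tfrac12(\dim x_j+\dim x_l),\\
   \dim w'\ &\le\ (l-j)\,h+\tfrac12(\dim y_j+\dim y_l).
\end{aligned}
\end{equation}
The edge $f_j$ has dimension zero over $f_0,e_1,\dots,e_j$. Hence $\dim(w/f_j)=\dim(w/x_j)$, or equivalently
$\dim(f_j/w)=\alpha_j$. By lemma~\ref{squarelem}, the pairs $(f_j,w)$, $(f_l,w)$, and $(f_l,w')$ all have the same
dimension, namely $\alpha_j+\dim w$. It follows first that
\begin{equation}\label{lower}
   \dim(f_j/w)\ =\ \alpha_j\ =\ \dim(f_l/w)\ \le\ \alpha_l\,,
\end{equation}
and second, using (\ref{alphas}) and (\ref{pathdims}), that
\begin{equation}\label{upper}
   \dim(f_l/w')\ =\ \alpha_j+\dim w-\dim w'\ \ge\ \alpha_l'+\df f_l-\df f_j-(l-j)\eta\,.
\end{equation}
The left side of (\ref{upper}) is at most $\alpha_l'$. Taking $j=0$, we find $\df f_l\le(l+1)\eta$ for every $l$.
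Substituting this bound for $\df f_j$ into (\ref{upper}), and using (\ref{etasmall}) and $\df f_l\ge0$, we get
\begin{equation}\label{smalldef}
   \df f_i\le\tau/4\quad(\,0\le i\le m\,),\qquad\quad \dim(f_l/w')\ge\alpha'_l-\tau/4\,.
\end{equation}
In particular, lemma~\ref{dimlem} shows that $\dim(p/x_i)$ and $\dim(p/y_i)$ are at least $\vt-\tau$.

According to (\ref{lower}) the $\alpha_i$ are nondecreasing. By the choice of $m$, we can therefore fix $j$ and
$l=j+k\le m$ so that $\alpha_l\le\alpha_j+\tau/2$. Then (\ref{alphas}) and (\ref{smalldef}) give
$\alpha_j'\le\alpha_l'+\tau$. Moreover $\dim w\ge kh-1$ and $\dim w'\ge\dim w-2n$, so both paths have dimension at
least $kh-M+1$.

We have now verified the hypotheses of proposition~\ref{mixprop} twice: for $f_j$ and $f_l$ along $w$, and for the
reverses of $f_l$ and $f_j$ along the reverse of $w'$. The two conclusions are
\[
   \alpha_l\ \ge\ \Delta+\vt-3\tau,\qquad \alpha_j'\ \ge\ \Delta+\vt-3\tau.
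\]
On the other hand, $\alpha_l+\alpha_j'\le\alpha_j+\alpha_j'+\tau\le\Delta+2+\tau$ by (\ref{alphas}). Hence
\[
   \Delta+2\vt-2\ \le\ 7\tau\ <\ \vt\,.
\]
If $\mu=\pm1$, the left side is $n-1\ge\vt$. If $\mu=0$, it is at least $2\vt$. This contradiction proves
theorem~\ref{expthm}, and with it theorems~\ref{heckethm} and~\ref{mainthm}.

\appendix

\section{Appendix: Proof of Proposition~\ref{finiteprop}}

Let $\Gamma$ be the image of $SL_n(\Z/p^2\Z)$ in $PGL_n(\Z/p^2\Z)$. It has index at most $n$, and acts transitively on
$\Omega_p^\mu$ because the diagonal matrices fix $a_\mu K_p$. For large $p$ it is an extension of $PSL_n(\F_p)$ by the
irreducible module $\mathfrak s=\mathfrak{sl}_n(\F_p)$. We begin with three elementary observations.

The extension does not split. Indeed, let $u=1+E_{12}$. The expression $\Ad(u^t)\xi$ is a polynomial in $t$ of degree at
most $2$, so its sum over $t\in\F_p$ vanishes. Hence every lift $u(1+p\xi)$ of $u$ has $p$-th power $1+pE_{12}\neq1$.

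If $\xi\in\mathfrak s$ is nonzero, every element of $\mathfrak s$ is a sum of $O_n(1)$ conjugates of $\pm\xi$. For
$\xi(t)=\Ad(1+tE_{ij})\xi$ is nonconstant for some $i\neq j$. According as its degree is $1$ or $2$, either
$\xi(t)-\xi(0)$ or $\xi(t+1)-\xi(t)-\xi(1)+\xi(0)$ runs through a line, and $n^2-1$ conjugates of this line span
$\mathfrak s$.

Every nontrivial irreducible representation of $\Gamma$ has dimension at least $(p-1)/2$. This is classical for
representations of $PSL_n(\F_p)$. Any other contains an orbit of nontrivial characters of $\mathfrak s$, and such an
orbit has at least $p$ elements.

We also use two theorems. Recall that an $L$-approximate group is a symmetric set $A$ containing the identity, such
that $A^2$ is covered by $L$ translates of $A$; then $|A^i|\le L^{i-1}|A|$. The weighted Balog-Szemer\'edi-Gowers
theorem \cite[lemma 1.4.1]{Tao} states that if a symmetric probability measure $\omega$ satisfies
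$\|\omega*\omega\|_2\ge L^{-1}\|\omega\|_2$, with $L\ge2$, then there is an $L^{O(1)}$-approximate group $A$ with
$|A|\le L^{O(1)}\|\omega\|_2^{-2}$, and a translate of $A$ of measure at least $L^{-O(1)}$. The product theorem
\cite{PS} (see also \cite{BGT}) states that a generating set $A$ of $PSL_n(\F_p)$ satisfies either
$A^3=PSL_n(\F_p)$ or $|A^3|\ge|A|^{1+\e_0}$, where $\e_0>0$ depends only on $n$.

\begin{proof}[Proof of proposition~\ref{finiteprop}]
Split $\nu$ according to the cosets of $\Gamma$. Pieces of mass at most $p^{-\beta/2}$ are acceptable, provided
$\kappa\le\beta/2$. After translating and normalizing each of the others, we may assume that $\nu$ is a probability
measure on $\Gamma$ giving mass at most $p^{-\beta/2}$ to proper cosets. It suffices to show that $\nu$ acts with norm
at most $p^{-\kappa}$ in each nontrivial irreducible representation of $\Gamma$.

Let $\nu_0=\check\nu*\nu$, where $\check\nu(g)=\nu(g^{-1})$, and let $\nu_{i+1}=\nu_i*\nu_i$. These measures obey the
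same bound on proper cosets. Let $\e>0$ be small in terms of $n$ and $\beta$. Since $p^{-n^2}\le\|\nu_i\|_2\le1$, some
$i\le n^2/\e$ satisfies $\|\nu_{i+1}\|_2\ge p^{-\e}\|\nu_i\|_2$. We obtain a $p^{O(\e)}$-approximate group $A$, with
$|A|\le p^{O(\e)}\|\nu_i\|_2^{-2}$, a translate of which has $\nu_i$-measure at least $p^{-O(\e)}$. By the bound on
cosets, its image $\overline A$ generates $PSL_n(\F_p)$ and has at least $p^{\beta/4}$ elements. As
$|\overline A{}^3|\le p^{O(\e)}|\overline A|$, the product theorem gives $\overline A{}^3=PSL_n(\F_p)$.

If $A^9$ met $\mathfrak s$ trivially, $A^3$ would be a subgroup splitting the extension. So $A^9$ contains a nonzero
element of $\mathfrak s$, and $A^{15}$ contains all its conjugates. Hence $A^{O_n(1)}$ contains $\mathfrak s$, and a
further bounded power is all of $\Gamma$. It follows that $|\Gamma|\,\|\nu_i\|_2^2\le p^{O_n(\e)}$.

The left side is the square of the Hilbert-Schmidt norm of $\nu_i$ in the regular representation, which contains each
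nontrivial irreducible representation at least $(p-1)/2$ times. In each of them $\nu_i$ therefore has norm at most
$p^{-1/4}$. That norm is the $2^{i+1}$-th power of the norm of $\nu$, so we may take
$\kappa=\min(\beta/2,\,2^{-n^2/\e-3})$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AS} N. Anantharaman and L. Silberman, {\it A Haar component for quantum limits on locally symmetric spaces},
Israel J. Math. {\bf 195} (2013).

\bibitem{Ba} A. I. Badulescu, {\it Global Jacquet-Langlands correspondence, multiplicity one and classification of
automorphic representations}, Invent. Math. {\bf 172} (2008).

\bibitem{BR} A. I. Badulescu and D. Renard, {\it Unitary dual of $GL(n)$ at archimedean places and global
Jacquet-Langlands correspondence}, Compos. Math. {\bf 146} (2010).

\bibitem{BB} M. Bays and E. Breuillard, {\it Projective geometries arising from Elekes-Szab\'o problems}, Ann. Sci.
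\'Ec. Norm. Sup\'er. {\bf 54} (2021).

\bibitem{BG} J. Bourgain and A. Gamburd, {\it Uniform expansion bounds for Cayley graphs of $SL_2(\F_p)$}, Ann. of
Math. {\bf 167} (2008).

\bibitem{BL} J. Bourgain and E. Lindenstrauss, {\it Entropy of quantum limits}, Comm. Math. Phys. {\bf 233} (2003).

\bibitem{BV} J. Bourgain and P. Varj\'u, {\it Expansion in $SL_d(\Z/q\Z)$, $q$ arbitrary}, Invent. Math. {\bf 188}
(2012).

\bibitem{BGT} E. Breuillard, B. Green, and T. Tao, {\it Approximate subgroups of linear groups}, Geom. Funct. Anal.
{\bf 21} (2011).

\bibitem{BM} F. Brumley and S. Marshall, {\it Lower bounds for Maass forms on semisimple groups}, Compos. Math.
{\bf 156} (2020).

\bibitem{EK} M. Einsiedler and A. Katok, {\it Invariant measures on $G/\Gamma$ for split simple Lie groups}, Comm. Pure
Appl. Math. {\bf 56} (2003).

\bibitem{Hou} J. Hou, {\it Restrictions of Maass forms on $SL(2,\mathbb C)$ to hyperbolic surfaces and geodesic tubes},
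arXiv:2410.17164.

\bibitem{HH} J. Hou and X. Huang, {\it $L^q$-norm bounds for arithmetic eigenfunctions via microlocal Kakeya-Nikodym
estimate}, arXiv:2602.05697.

\bibitem{Hr} E. Hrushovski, {\it On pseudo-finite dimensions}, Notre Dame J. Form. Log. {\bf 54} (2013).

\bibitem{IS} H. Iwaniec and P. Sarnak, {\it $L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math.
{\bf 141} (1995).

\bibitem{Ki} H. Ki, {\it $L^4$-norms and sign changes of Maass forms}, preprint (2023).

\bibitem{Li} X. Li, {\it Upper bounds on $L$-functions at the edge of the critical strip}, Int. Math. Res. Not. (2010).

\bibitem{Lin} E. Lindenstrauss, {\it Invariant measures and arithmetic quantum unique ergodicity}, Ann. of Math.
{\bf 163} (2006).

\bibitem{LRS} W. Luo, Z. Rudnick, and P. Sarnak, {\it On the generalized Ramanujan conjecture for $GL(n)$}, Proc.
Sympos. Pure Math. {\bf 66}, part 2 (1999).

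\bibitem{Ma} S. Marshall, {\it $L^p$ norms of higher rank eigenfunctions and bounds for spherical functions}, J. Eur.
Math. Soc. {\bf 18} (2016).

\bibitem{MW} C. M\oe glin and J.-L. Waldspurger, {\it Le spectre r\'esiduel de $GL(n)$}, Ann. Sci. \'Ec. Norm. Sup\'er.
{\bf 22} (1989).

\bibitem{No} M. V. Nori, {\it On subgroups of $GL_n(\F_p)$}, Invent. Math. {\bf 88} (1987).

\bibitem{PS} L. Pyber and E. Szab\'o, {\it Growth in finite simple groups of Lie type}, J. Amer. Math. Soc. {\bf 29}
(2016).

\bibitem{RS} Z. Rudnick and P. Sarnak, {\it The behaviour of eigenstates of arithmetic hyperbolic manifolds}, Comm.
Math. Phys. {\bf 161} (1994).

\bibitem{SV} L. Silberman and A. Venkatesh, {\it Entropy bounds and quantum unique ergodicity for Hecke eigenfunctions
on division algebras}, arXiv:1606.02267.

\bibitem{So} C. D. Sogge, {\it Concerning the $L^p$ norm of spectral clusters for second-order elliptic operators on
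compact manifolds}, J. Funct. Anal. {\bf 77} (1988).

\bibitem{SZ} C. D. Sogge and S. Zelditch, {\it Lower bounds on the Hausdorff measure of nodal sets}, Math. Res. Lett.
{\bf 18} (2011).

\bibitem{Tao} T. Tao, {\it Expansion in finite simple groups of Lie type}, Grad. Stud. Math. {\bf 164}, Amer. Math.
Soc., 2015.

\bibitem{TZ} J. Thorner and A. Zaman, {\it An unconditional $GL_n$ large sieve}, Adv. Math. {\bf 378} (2021).

\bibitem{Ti} J. Tits, {\it Repr\'esentations lin\'eaires irr\'eductibles d'un groupe r\'eductif sur un corps
quelconque}, J. Reine Angew. Math. {\bf 247} (1971).

\end{thebibliography}

\end{document}
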